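\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Example}[Thm]{Example}
\newcommand{\C}{\mathbf{C}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\setcounter{tocdepth}{1}
\title{Commuting polynomial maps of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

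\begin{abstract}
We treat the problem of Julia, Fatou and Ritt for arbitrary dominant polynomial maps of $\C^2$. If two such maps commute and their dynamical degrees are multiplicatively independent, then each has an iterate that preserves a fibration or is a quotient of a monomial map. This was known for automorphisms and for maps extending holomorphically to $\PP^2$. The main tool is a positive measure on the tree of valuations at infinity, which we show has finite support when the two maps rescale it by independent factors. Maps of maximal topological degree are handled by a formal conjugacy, from which the root systems $A_2$, $B_2$ and $G_2$ emerge.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
Julia~\cite{Ju}, Fatou~\cite{Fa2} and Ritt~\cite{Ri} determined the pairs of commuting rational maps of the Riemann sphere; see also~\cite{Er}. When the two degrees are multiplicatively independent, the maps are power maps, Chebyshev polynomials up to sign, or Latt\`es maps. In each case they come from endomorphisms of an algebraic group. Our aim is to prove the corresponding statement for polynomial maps of $\C^2$.

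\smallskip
The degree of a map $f$ of the plane depends on the coordinates, so one replaces it by the \emph{dynamical degree} $\lambda_1(f)=\lim_n(\deg f^n)^{1/n}$. We write $\lambda_2(f)$ for the topological degree. It satisfies $\lambda_2\le\lambda_1^2$.

Veselov~\cite{Ve1} and Hoffman and Withers~\cite{HW} attached commuting families of polynomial maps to root systems, and Veselov raised the problem of finding all commuting polynomial maps~\cite{Ve2}. Two extreme cases are understood. For automorphisms, where $\lambda_2=1$, centralizers were described by Lamy~\cite{La}, and Cantat~\cite{Ca} treated birational maps. For maps that extend holomorphically to $\PP^2$, so that $\lambda_2=\lambda_1^2$, commuting pairs with independent degrees were classified by Dinh~\cite{Di}. Dinh and Sibony~\cite{DS} extended this to endomorphisms of $\PP^k$, and Kaufmann~\cite{Ka} treated equal degrees in the plane. As far as we know, the problem has remained open for general polynomial maps. Such a map may contract curves, need not be proper, and has indeterminacy points at infinity.

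We prove that \emph{if two dominant polynomial maps of $\C^2$ commute and have multiplicatively independent dynamical degrees, then each of them has an iterate that preserves a fibration or is a quotient of a monomial map} (Theorem~\ref{T-main}). No further assumption is made, and neither alternative can be omitted. We do not address pairs with dependent degrees, for which one would ask for a common iterate.

\smallskip
When $\lambda_2(f)<\lambda_1(f)^2$, the degrees of the iterates of $f$ define a potential on the tree of valuations at infinity. Its Laplacian $\rho$ is a positive measure, the \emph{tree measure} of $f$. To each branch of the tree we assign its mass divided by its multiplicity. Away from a finite subtree, every map commuting with $f$ multiplies this ratio by a constant. Two independent constants turn out to be incompatible with an infinite support. When the support is finite, the geometry of $f$ can be read off from its points.

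The potential theory used here is due to Favre and Jonsson~\cite{FJ1,FJ2}. The ratio of mass to multiplicity is the quantity that controls their attenuation theorem in~\cite{FJ2}. The dynamics on the tree was developed in~\cite{FJ3,BFJ,FJ4}. The idea of regarding $\supp\rho$ as a Julia set, and of arguing according to its size, comes from Xie's work on the dynamical Mordell--Lang conjecture~\cite{Xi}. In one variable, a comparison of two scalings near a periodic point appears in~\cite{Le}.

\smallskip
The paper is organized as follows. Section~\ref{S-tree} collects the results on valuations that we need. Section~\ref{S-comm} contains the statements and an elementary counting lemma. In Section~\ref{S-measure} we prove that the tree measure has finite support, and in Section~\ref{S-atomic} we describe the maps with this property. Section~\ref{S-max} deals with the case $\lambda_2=\lambda_1^2$. There we compare $f$ with its leading homogeneous part, as Bedford and Jonsson~\cite{BJ} did analytically for maps of $\PP^2$. The argument does not use~\cite{Di} or~\cite{DS}.

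\section{The valuative tree at infinity}\label{S-tree}
The material of this section comes from~\cite[Section~7 and Appendix~A]{FJ3} and~\cite[Sections~1--2 and Appendix~A]{FJ4}; see also~\cite{BFJ,Xi}. We set $R=\C[x,y]$ and $K=\C(x,y)$. A \emph{map} is a dominant polynomial map of $\C^2$, unless otherwise stated.

\subsection{Valuations}
Let $\cV$ be the set of valuations $v:R\to(-\infty,+\infty]$ that are trivial on $\C^*$ and satisfy $\min\{v(x),v(y)\}=-1$. Functions on $\cV$ are extended homogeneously to the cone $\R_{>0}\cV$. The set $\cV$ is compact and locally connected for pointwise convergence. For the pointwise order it is a tree with root $v_0=-\deg$.

Its ends are the curve valuations and the infinitely singular valuations. The other points are \emph{quasimonomial}, and are either divisorial or irrational. Branch points are divisorial. An irrational valuation has value group $\Z^2$ and residue field $\C$.

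The \emph{skewness} $\alpha$ decreases along segments starting at the root, and $\alpha(v_0)=1$. It is rational at divisorial points, irrational at irrational points, and $-\infty$ at curve valuations. The \emph{multiplicity} $m$ is nondecreasing and integer valued, jumps only at divisorial points, and is infinite exactly at the infinitely singular points. The \emph{thinness} $A$ satisfies $dA=-m\,d\alpha$. For $P\in R\setminus\{0\}$,
\begin{equation}\label{e-poly}
 -v(P)=\sum_c n_c\,\alpha(v\wedge c),\qquad n_c>0,
\end{equation}
where $c$ runs over the valuations of the branches of $\{P=0\}$ at infinity.

\subsection{Discs}
A \emph{disc} based at $v$ is a component $U$ of $\cV\setminus\{v\}$ not containing the root. Its closure is $U\cup\{v\}$. We let $m(U)$ be the limit of $m(u)$ as $u$ decreases to $v$ in $U$. For $v<w$, we denote by $U_v(w)$ the disc based at $v$ that contains $w$.

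For a finite set $Q$ of nonzero polynomials, let $T(Q)$ be the finite tree spanned by the root and their branches at infinity. The components of $\cV\setminus T(Q)$ are discs. By~\eqref{e-poly}, a disc $U$ is disjoint from $T(Q)$ iff $u\mapsto u(P)$ is constant along an initial segment of $U$ for every $P\in Q$. These functions are then constant on $\overline U$.

\subsection{Classes and potentials}
Consider the compactifications obtained from $\PP^2$ by blowing up points at infinity. Their boundaries are trees of smooth rational curves. Real divisors supported on the boundary, identified under pullback, are called \emph{Cartier classes}. The intersection form has Minkowski signature. We denote by $L^2$ the completion for the norm $\|Z\|^2=2(Z\cdot Z_{v_0})^2-Z\cdot Z$, where $Z_{v_0}$ is the line at infinity. The Hodge index theorem holds in $L^2$.

Each $v$ with finite skewness has a class $Z_v\in L^2$, and $Z_v\cdot Z_w=\alpha(v\wedge w)$. The function $\dist(v,w)=\|Z_v-Z_w\|^2$ is the tree metric defined by $\alpha$. We regard a class $Z$ as the function $Z(v)=Z\cdot Z_v$.

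A Cartier class is a finite sum $\sum q_EZ_E$ over divisorial points $E$, where $q_E$ is a positive multiple of the degree of $Z$ on the curve $E$. Cartier classes define a dense set of continuous functions on $\cV$. A nef class $\theta$ corresponds to a finite positive measure $\rho$ with
\begin{equation}\label{e-pot}
 \theta(v)=\int\alpha(v\wedge w)\,d\rho(w),\qquad
 \theta\cdot\theta=\int\theta\,d\rho .
\end{equation}
The function $\theta$ is nonnegative, nonincreasing and continuous on segments, and $\theta\cdot Z=\int Z\,d\rho$ for every Cartier class $Z$.

\subsection{Action of a map}\label{S-action}
For a map $k=(k_1,k_2)$, set $(k_*v)(P)=v(P\circ k)$ and $d(k,v)=-\min\{0,v(k_1),v(k_2)\}$. On the open subtree $\cD_k=\{d(k,\cdot)>0\}$ we write $k_*v=d(k,v)\,k_\bullet v$ with $k_\bullet v\in\cV$. The map $k_\bullet$ preserves the types of points.

The set $\overline{\cD}_k\setminus\cD_k$ is finite, and $k_\bullet$ extends continuously to $\overline{\cD}_k$, with finite fibers. Every segment of $\overline{\cD}_k$ is a finite union of segments on which $k_\bullet$ is injective. For quasimonomial $v\in\cD_k$ we have the Jacobian formula
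\begin{equation}\label{e-jac}
 A(k_*v)=A(v)+v(\Jac k).
\end{equation}
We put $T_k=T(k_1,k_2,\Jac k)$.

The map $k$ induces bounded adjoint operators $k^*$ and $k_*$ on $L^2$. They preserve nef classes and satisfy $k_*k^*=\lambda_2(k)$. Moreover $k_*Z_v=d(k,v)Z_{k_\bullet v}$, which is zero when $d(k,v)=0$.

\subsection{Eigenclasses}\label{S-eigen}
Suppose that $\lambda_2(f)<\lambda^2$, where $\lambda=\lambda_1(f)$. There are a valuation $v_*$ with $\alpha(v_*)\ge0$ and $f_*v_*=\lambda v_*$, called the \emph{eigenvaluation}, and a nef class $\theta$ with $f^*\theta=\lambda\theta$ and $\theta\cdot Z_{v_*}=1$, such that
\begin{equation}\label{e-gap}
 \lambda^{-n}f^{n*}Z\to(Z\cdot Z_{v_*})\,\theta
 \quad\text{and}\quad
 \lambda^{-n}f^n_*Z\to(Z\cdot\theta)\,Z_{v_*}
\end{equation}
for all $Z\in L^2$. Since $\lambda^2\theta\cdot\theta=\lambda_2(f)\,\theta\cdot\theta$, we have $\theta\cdot\theta=0$. The measure $\rho$ associated with $\theta$ is the \emph{tree measure} of $f$.

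We record two consequences of~\eqref{e-gap}. If $v$ is quasimonomial and $\theta(v)>0$, then $f_\bullet^nv\to v_*$. Also, the operators $\lambda^{-n}f^n_*$ are uniformly bounded. Applying them to $Z_v-Z_{v_*}$ gives a constant $C\ge1$ such that
\begin{equation}\label{e-stable}
 \dist(f_\bullet^nv,v_*)\le C\dist(v,v_*)
\end{equation}
for all $n$, whenever $\dist(v,v_*)$ is small enough.

\section{Commuting maps}\label{S-comm}
Two positive numbers $a,b$ are \emph{independent} if $a^p=b^q$, with $p,q\in\Z$, forces $p=q=0$. A \emph{monomial map} is a surjective endomorphism of $(\C^*)^2$ followed by a translation.

\begin{Def}
A map $f$ \emph{preserves a fibration} if $P\circ f\in\C(P)$ for some nonconstant $P\in K$. It is a \emph{quotient of a monomial map} $M$ if $\pi\circ M=f\circ\pi$ for some dominant rational map $\pi:(\C^*)^2\dashrightarrow\C^2$.
\end{Def}

\begin{Thm}\label{T-main}
Let $f$ and $g$ be commuting dominant polynomial maps of $\C^2$ such that $\lambda_1(f)$ and $\lambda_1(g)$ are independent. Then some iterate of $f$ preserves a fibration or is a quotient of a monomial map. The same holds for $g$.
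\end{Thm}

\begin{Example}
The maps $(p(x),y)$ and $(x,q(y))$ commute for all polynomials $p$ and $q$, so the first alternative is needed. The map $(x^2y,xy)$ commutes with $(x^3,y^3)$. Its dynamical degree is $(3+\sqrt5)/2$, and no iterate of it preserves a fibration. So the second alternative is needed as well.
\end{Example}

Theorem~\ref{T-main} follows at once from the next two results, in which $f$ and $g$ satisfy its hypotheses.

\begin{Thm}\label{T-nonres}
Suppose that $\lambda_2(f)<\lambda_1(f)^2$. Then one of the following holds:
\begin{itemize}
\item[(i)] there is a nonconstant $P\in R$ such that $P\circ f$ and $P\circ g$ belong to $\C[P]$;
\item[(ii)] $f$ and $g$ are quotients of monomial maps by the same map $\pi$.
\end{itemize}
\end{Thm}

\begin{Thm}\label{T-res}
Suppose that $\lambda_2=\lambda_1^2$ for both maps, and that no iterate of $f$ preserves a fibration. Then an iterate of $f$ is a quotient of a power map $(\xi^d,\eta^d)$. In suitable coordinates, the components of $\pi$ are Laurent polynomials whose supports are invariant under a Weyl group of type $A_2$, $B_2$ or $G_2$.
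\end{Thm}

Both proofs use the following observation.

\begin{Lemma}\label{L-count}
Let $a,b>1$, and let $M\subset(0,\infty)$ be infinite and bounded. If $aM\setminus M$ and $bM\setminus M$ are finite, then $a$ and $b$ are dependent.
\end{Lemma}
\begin{proof}
For $t\in M$, the sequence $a^nt$ first leaves $M$ at a point of $aM\setminus M$, and $b^nt$ first leaves at a point of $bM\setminus M$. Two distinct elements $t,t'$ have the same pair of exit points. Then $t/t'\ne1$ is a power of both $a$ and $b$.
\end{proof}

\section{The tree measure of a commuting pair}\label{S-measure}
Fix a map $f$ with $\lambda_2(f)<\lambda^2$, and keep the notation of Section~\ref{S-eigen}. Let $k$ be a map commuting with $f$. Then $k^*\theta$ is a nonzero eigenvector of $f^*$ with eigenvalue $\lambda$, so~\eqref{e-gap} gives
\begin{equation}\label{e-mult}
 k^*\theta=a(k)\theta,\qquad k_*\theta=b(k)\theta,\qquad a(k)b(k)=\lambda_2(k).
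\end{equation}
The positive numbers $a(k)$ and $b(k)$ are multiplicative in $k$, and $a(f)=\lambda$. In the same way $k_*Z_{v_*}=a(k)Z_{v_*}$, so $k_\bullet$ fixes $v_*$. Pairing the second identity in~\eqref{e-mult} with Cartier classes yields
\begin{equation}\label{e-conf}
 (k_\bullet)_*\bigl(d(k,\cdot)\rho\bigr)=b(k)\rho .
\end{equation}
This section is devoted to the following result.

\begin{Thm}\label{T-finite}
Let $g$ commute with $f$. If $\lambda$ and $a(g)$ are independent, then $\rho$ is supported on finitely many quasimonomial valuations.
\end{Thm}

Replacing $g$ by $gf^n$, we may assume that $a(g)>1$. We may also replace both maps by iterates.

\subsection{The Julia set}
Put
\[
 \cB=\{\theta>0\},\qquad \cJ=\overline{\cB}\setminus\cB,\qquad \Sigma=\supp\rho,
\]
and let $\Sigma'$ be the set of accumulation points of $\Sigma$. Thus $\cJ$ consists of the first zeros of $\theta$ on segments starting at the root.

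Since $\theta\cdot\theta=0$, we have $\rho(\cB)=0$. By~\eqref{e-pot}, $\theta$ strictly decreases along an initial segment of a disc $U$ iff $\rho(U)>0$. Hence a disc based at a zero of $\theta$ has no mass, whereas $U_v(w)$ has positive mass when $v<w$ and $w\in\cJ$. It follows that $\rho$ is carried by $\cJ$, and that $\cJ$ is a dense subset of $\Sigma$.

For $k$ commuting with $f$, \eqref{e-mult} gives $\cB\subset\cD_k$ and
\begin{equation}\label{e-green}
 a(k)\,\theta(v)=d(k,v)\,\theta(k_\bullet v),\qquad v\in\overline{\cD}_k .
\end{equation}
At the ends of the tree this follows by continuity along segments. So $k_\bullet$ preserves $\cB$ and $\overline\cB$, and sends $\cJ\cap\cD_k$ into $\cJ$. As $k_\bullet$ is continuous with finite fibers and $\cJ\setminus\cD_k$ is finite, $k_\bullet$ also preserves $\Sigma'$.

\subsection{Slopes}
The \emph{slope} of a disc $U$ is
\[
 \sigma(U)=\rho(U)/m(U)\le\rho(\cV).
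\]
By~\eqref{e-pot}, it equals $-d\theta/dA$ at the base of $U$, in the direction of $U$.

\begin{Lemma}\label{L-slope}
Let $k$ commute with $f$, and let $U$ be a disc of positive mass, based at $v$ and disjoint from $T_k$. Then $k_\bullet$ is increasing on $\overline U$ and maps $U$ into a disc $U'$ based at $k_\bullet v$, and
\[
 \sigma(U')=a(k)\,\sigma(U).
\]
If $U$ is also disjoint from $T(Q\circ k)$, then $U'$ is disjoint from $T(Q)$.
\end{Lemma}
\begin{proof}
We have $v\in\cB$. On $\overline U$ the functions $d(k,u)$ and $u(\Jac k)$ are constants $d>0$ and $c$. By~\eqref{e-jac} and~\eqref{e-green},
\begin{equation}\label{e-affine}
 A(k_\bullet u)=\frac{A(u)+c}{d},\qquad \theta(k_\bullet u)=\frac{a(k)}{d}\,\theta(u).
\end{equation}
A path along which $A$ strictly increases is an increasing segment. This gives the first assertion, and the formula for the slope follows from~\eqref{e-affine}. Under the last hypothesis, $(k_\bullet u)(P)=u(P\circ k)/d$ is constant on $\overline U$ for each $P\in Q$. Hence $U'$ does not meet $T(Q)$.
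\end{proof}

\subsection{A neighborhood of the eigenvaluation}
From now on $\lambda$ and $a(g)$ are independent.

\begin{Prop}\label{P-fatou}
The eigenvaluation $v_*$ does not belong to $\Sigma$.
\end{Prop}
\begin{proof}
Suppose first that $v_*$ is infinitely singular. For $v<v_*$ close to $v_*$, the disc $U_v(v_*)$ misses $T_f$. If it had positive mass, then Lemma~\ref{L-slope} and~\eqref{e-stable} would produce discs of slope $\lambda^n\sigma(U_v(v_*))$ for all $n$. This is impossible, since slopes are bounded.

Now let $v_*$ be quasimonomial. Only finitely many discs based at $v_*$ have positive mass. Otherwise their slopes would form an infinite set, because the masses are summable. All but finitely many of these discs miss $T_f\cup T_g$, so Lemmas~\ref{L-slope} and~\ref{L-count} would contradict independence.

Choose a tree $S=T(Q)$ that contains $T_f$ and $v_*$, and meets every component of $\cV\setminus\{v_*\}$ of positive mass. Put $S_r=\{v\in S:0<\dist(v,v_*)<r\}$. For small $r$ we have $S_r\subset\cB$, and the following hold:
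\begin{itemize}
\item a component of $\cV\setminus S$ based on $S_r$ is disjoint from $T(Q\circ f)$;
\item if $v\in S_r$, then $f_\bullet v\ne v_*$, and $f_\bullet v$ lies either in $S$ or in a component of $\cV\setminus\{v_*\}$ of zero mass.
\end{itemize}
Indeed, $T(Q\circ f)$ meets only finitely many components of $\cV\setminus S$, and $f_\bullet$ sends germs of segments at $v_*$ to germs of segments.

Let $U$ be a component of $\cV\setminus S$ of positive mass based at $v\in S_{r/C}$. The disc $U'$ of Lemma~\ref{L-slope} has positive mass and misses $S$. It lies in the same component of $\cV\setminus\{v_*\}$ as $f_\bullet v$, so $f_\bullet v\in S$. By~\eqref{e-stable} we have $f_\bullet v\in S_r$, and the argument can be repeated indefinitely. Again the slopes tend to infinity, so there is no such $U$.

The points that retract to $S_{r/C}\cup\{v_*\}$ therefore form a neighborhood of $v_*$ of zero mass.
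\end{proof}

Let $N$ be an open neighborhood of $v_*$ disjoint from $\Sigma$. The open set
\[
 \bigcup_n\{v\in\cD_{f^n}:f_\bullet^nv\in N\}
\]
misses $\cJ$, and hence $\Sigma$. It contains every quasimonomial point of $\cB$. On the other hand, if $w\in\Sigma$ and $v<w$, then $U_v(w)$ has positive mass, so $v\in\cB$. We conclude that
\begin{equation}\label{e-anti}
 [v_0,w)\subset\cB\setminus\Sigma\qquad\text{for all }w\in\Sigma,
\end{equation}
and that each point of $\Sigma$ lies in $\cJ$ or is an end of $\cV$. In particular, a finite tree contains only finitely many points of $\Sigma$.

Let $w\in\Sigma$ and $u<w$. Since $\Sigma$ is compact and misses $[v_0,u]$, only finitely many discs of positive mass branch off that segment. Thus $v\mapsto\sigma(U_v(w))$ is a positive nonincreasing function on $[v_0,w)$ with finitely many values on each $[v_0,u]$. We denote its set of values by $M(w)$.

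\subsection{A periodic point}
\begin{Prop}\label{P-per}
If $\Sigma$ is infinite, then $\Sigma'$ contains a periodic point of $f_\bullet$.
\end{Prop}

We need a surjectivity statement, which is proved afterwards.

\begin{Lemma}\label{L-onto}
Let $F$ be a map, $D$ a disc based at a divisorial point $u$, and $W$ a component of $\{v\in\cD_F:F_\bullet v\in D\}$ not containing the root. Then $F_\bullet(W)$ contains every divisorial point of $D$.
\end{Lemma}

\begin{proof}[Proof of Proposition~\ref{P-per}]
Let $z$ be a cluster point of an orbit in the nonempty compact set $\Sigma'$. We do not have $z\le v_*$, by Proposition~\ref{P-fatou} and the fact that $\theta$ vanishes at quasimonomial points of $\Sigma$. So there is a divisorial $u_0<z$ such that the closure of $D_0=U_{u_0}(z)$ does not contain $v_*$.

We have $f_\bullet^nu_0\to v_*$. Hence there is an iterate $F$ of $f$ such that $F_\bullet u_0\notin\overline D_0$ and some point of $\Sigma'\cap D_0$ is mapped into $D_0$. By continuity, some point of $\cB\cap D_0$ is mapped into $D_0$ too. Let $W_1$ be its component in $F_\bullet^{-1}(D_0)\cap\cD_F$. Then $W_1\subset D_0$.

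The point $u_1=\inf W_1$ lies in $\cD_F$ and satisfies $F_\bullet u_1=u_0$. So it is divisorial, and $u_1>u_0$. Let $D_1\subset D_0$ be the disc based at $u_1$ that contains $W_1$. By Lemma~\ref{L-onto}, some component $W_2$ of $F_\bullet^{-1}(D_1)\cap\cD_F$ is contained in $W_1$. Continuing in this way, we obtain points $u_0<u_1<\cdots$ and nested discs $D_j\supset W_j$ based at $u_j$, with $F_\bullet u_{j+1}=u_j$ and $F_\bullet(W_{j+1})\subset D_j$. The $u_j$ lie in $\cB$, and their limit $w$ is fixed by $F_\bullet$.

We claim that each $\cJ\cap D_j$ is infinite. This holds for $j=0$. Given $w'\in\cJ\cap D_j$, take divisorial points of $\cB\cap D_j$ tending to $w'$. By Lemma~\ref{L-onto} and~\eqref{e-green}, they have preimages in $\cB\cap W_{j+1}$. A cluster point $v$ of these preimages satisfies $F_\bullet v=w'$. So $v\in D_{j+1}\cap\overline\cB$, and $\theta(v)=0$ by~\eqref{e-green}. The claim follows by induction.

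Choose distinct points $z_j\in\cJ\cap D_j$. They have a cluster point $w''\in\Sigma'$, and $w''\ge w$. If $w''>w$, then $w$ is a fixed quasimonomial point of $\cB$ by~\eqref{e-anti}. This forces $w=v_*$, which is excluded. Hence $w=w''\in\Sigma'$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L-onto}]
Let $w\in D$ be divisorial, and consider the Cartier class $\psi=F^*(Z_u-Z_w)=\sum q_EZ_E$. As a function,
\[
 \psi(v)=d(F,v)\bigl(\alpha(u\wedge F_\bullet v)-\alpha(w\wedge F_\bullet v)\bigr).
\]
Thus $W$ is a component of $\{\psi>0\}$, and $\psi$ attains a positive maximum on $W$.

At a point other than the root and the points $E$ with $q_E\ne0$, the outgoing derivatives of $\psi$ with respect to the tree metric add up to zero. By the maximum principle, $q_E\ne0$ for some $E\in W$. The projection formula then shows that $Z_u-Z_w$ has nonzero degree on the curve $F_\bullet E$. Hence $F_\bullet E\in\{u,w\}\cap D=\{w\}$.
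\end{proof}

\subsection{Proof of Theorem~\ref{T-finite}}
We begin by excluding three configurations. Let $Q$ consist of the components and the Jacobians of $f$ and $g$, so that $T(Q)=T_f\cup T_g$.

\smallskip
\emph{(a) A point $w\in\Sigma\setminus T(Q)$ fixed by both maps.}
For $v<w$ close to $w$, Lemma~\ref{L-slope} gives
\[
 \sigma(U_{f_\bullet v}(w))=\lambda\,\sigma(U_v(w)),
\]
and similarly for $g$. The limit of $\sigma(U_v(w))$ as $v\to w$ must therefore be zero, so $M(w)$ is infinite. The sets $\lambda M(w)\setminus M(w)$ and $a(g)M(w)\setminus M(w)$ are finite. This contradicts Lemma~\ref{L-count}.

\smallskip
\emph{(b) A point $w\in\Sigma'\cap T(Q)$ fixed by both maps.}
Consider the components of $\cV\setminus T(Q)$ of positive mass that are based on $[v_0,w)$. There are infinitely many of them, because $w\in\Sigma'$ and no mass lies beyond $w$. Their bases tend to $w$, and their slopes form an infinite bounded set.

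Each of the two maps sends a terminal segment of $[v_0,w)$ onto a segment of $\cB$ ending at $w$. This is again a terminal segment of $[v_0,w)$. All but finitely many of our discs miss $T(Q\circ f)\cup T(Q\circ g)$. So Lemma~\ref{L-slope} sends all but finitely many of them into discs of the same family. Once more Lemma~\ref{L-count} gives a contradiction.

\smallskip
\emph{(c) A fixed point $w\in\Sigma'$ of $f_\bullet$ with infinite orbit under $g_\bullet$.}
The points $w_j=g_\bullet^jw\in\Sigma'$ are all fixed by $f_\bullet$. After discarding finitely many of them, we may assume that none lies in $T(Q)$. Let $U_j$ be the component of $\cV\setminus T_f$ containing $w_j$, and let $t_j$ be its base. For $v\in[t_j,w_j)$ we have $f_\bullet v<w_j$ and
\[
 \sigma(U_{f_\bullet v}(w_j))=\lambda\,\sigma(U_v(w_j)).
\]
Thus $f_\bullet v<v$, and the orbit of $v$ eventually enters $[v_0,t_j)$.

In particular $f_\bullet t_j<t_j$, so the disc $U_j'$ of Lemma~\ref{L-slope} meets $T_f$. By the last assertion of that lemma, $U_j$ meets $T(Q\circ f)$. There are only finitely many such discs $U_j$. Consequently there is a finite set $\Phi$ such that $M(w_j)\subset\lambda^{\Z}\Phi$ for all $j$.

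By Lemma~\ref{L-slope} applied to $g$, for each $j$ there is $t\in M(w_0)$ with $a(g)^jt\in M(w_j)$. So the powers of $a(g)$ lie in finitely many classes modulo $\lambda^{\Z}$, contrary to independence.

\smallskip
If $\Sigma$ is infinite, Proposition~\ref{P-per} provides a point of $\Sigma'$ fixed by an iterate of $f$. Its orbit under $g_\bullet$ is either infinite or contains a periodic point. After passing to iterates we are in one of the cases (a)--(c). Hence $\Sigma$ is finite.

By~\eqref{e-conf}, both maps permute $\Sigma$, and suitable iterates fix it pointwise. An infinitely singular point of $\Sigma$ would put us in case (a). A curve valuation cannot be an atom of $\rho$, because $\theta\ge0$. This completes the proof. \qed

\section{Atomic tree measures}\label{S-atomic}
We keep the notation of Section~\ref{S-measure}. The next result needs no independence assumption.

\begin{Thm}\label{T-atomic}
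Suppose that $\rho=\sum_{i=1}^rc_i\delta_{w_i}$, with $c_i>0$ and distinct quasimonomial $w_i$. Then conclusion (i) or (ii) of Theorem~\ref{T-nonres} holds for every map $g$ commuting with $f$.
\end{Thm}

Here $\cJ=\{w_1,\dots,w_r\}$. By~\eqref{e-conf}, every map $k$ commuting with $f$ permutes the valuations $c_iw_i$ up to the common factor $b(k)$. The sets
\[
 R_0=\{P\in R: w_i(P)\ge0\ \text{for all }i\},\qquad
 \cM=\Bigl\{P\in R\setminus\{0\}:\sum_ic_iw_i(P)=0\Bigr\}
\]
are therefore stable under $k^*$. Also, \eqref{e-poly} gives
\begin{equation}\label{e-neg}
 \sum_ic_iw_i(P)=-\sum_cn_c\,\theta(c)\le0\qquad(P\ne0).
\end{equation}
The stability of $R_0$ and $\cM$ holds for the original maps, so we are free to replace $f$ by an iterate. We may then assume that $f_*w_i=\mu w_i$ for all $i$, where $\mu=b(f)<\lambda$.

\subsection{Linearization}
For $v\in\overline\cB$ put $e(v)=(\alpha(v\wedge w_i))_i\in\R^r$. With $c=(c_i)$, we have $\theta(v)=c\cdot e(v)$.

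\begin{Lemma}\label{L-lin}
There is a rational matrix $\Lambda$, with characteristic polynomial $(t-\lambda)(t-\mu)^{r-1}$, such that $e(f_*v)=\Lambda e(v)$ on $\overline\cB$. If $\lambda\in\Q$, then the $w_i$ are divisorial and $c$ is proportional to a rational vector. If $\lambda\notin\Q$, then $r=2$ and the $w_i$ are irrational.
\end{Lemma}
\begin{proof}
Pick divisorial points $w_i^+\ge w_i$. On $\overline\cB$ the function $Z_{w_i^+}$ coincides with $e_i$. Write $f^*Z_{w_i^+}=\sum q_EZ_E$ with $q_E\in\Q$. If $E\in\cB$, then $f_\bullet E\in\cB$ differs from $w_i^+$, so $q_E=0$ by the projection formula. If $E\notin\cB$, then $E\ge w_j$ for some $j$, and $Z_E=e_j$ on $\overline\cB$. This defines $\Lambda$.

The functions $e_i$ are linearly independent, as one sees near the points $w_j$. So $c$ is a left eigenvector of $\Lambda$ with eigenvalue $\lambda$. The vectors $e(w_j)$ are eigenvectors with eigenvalue $\mu$. They are the columns of the matrix $(Z_{w_i}\cdot Z_{w_j})$, whose kernel is $\R c$ by the Hodge index theorem. Hence they span the hyperplane $c^\perp$, which gives the characteristic polynomial.

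If $\lambda\in\Q$, then $c$ is rational up to scaling. The numbers $\alpha(w_i\wedge w_j)$, $j\ne i$, are rational, so $\theta(w_i)=0$ shows that $\alpha(w_i)\in\Q$. If $\lambda\notin\Q$, then $\mu$ is conjugate to $\lambda$ and $r=2$. The value group of $w_i$ is stable under multiplication by $\mu$, so $w_i$ is irrational.
\end{proof}

\subsection{The rational case}
Assume that $\lambda\in\Q$. On a compactification $X$ containing all the $w_i$, a multiple of $\theta$ is an effective integral divisor $Z$. It does not contain the curves $w_i$, and it has degree zero on every other boundary curve. Its support is a disjoint union of trees of smooth rational curves, so $\cO(Z)$ is trivial on $Z_{\rm red}$.

Choose $n$ such that $\lambda^n$ exceeds all coefficients of $Z$. Take a compactification $X'$ dominating $X$ on which $f^n$ induces a morphism $F:X'\to X$. Let $Z'$ be the pullback of $Z$ under the birational morphism $X'\to X$. Then $F^*Z=\lambda^nZ'$ and $F^*Z_{\rm red}\ge Z'$. Thus $F$ maps the scheme $Z'$ into $Z_{\rm red}$, and $\cO(F^*Z)$ is trivial on $Z'$.

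Since $H^1(Z',\Z)=0$, the exponential sequence shows that $\operatorname{Pic}(Z')$ is torsion free. Hence $\cO(Z')|_{Z'}$ is trivial. As $H^1(X',\cO)=0$, we obtain $h^0(X',Z')\ge2$. In other words, $R_0$ contains a nonconstant polynomial.

For nonconstant $P\in R_0$, the polar divisor $Z_P(v)=\max\{0,-v(P)\}$ is nef and orthogonal to $\theta$. So it is proportional to $\theta$. If $P,P'\in R_0$ were algebraically independent, we would have $Z_P\cdot Z_{P'}>0$, contradicting $\theta\cdot\theta=0$.

Thus the fraction field of $R_0$ has transcendence degree one and contains a nonconstant polynomial. By the theorem of L\"uroth, Gordan and Noether~\cite[Chapter~1]{Sch}, it equals $\C(P)$ for a polynomial $P$. This field is stable under both maps and $\C(P)\cap R=\C[P]$, which proves (i).

\subsection{The irrational case}
Assume that $\lambda\notin\Q$.

\begin{Lemma}\label{L-jac}
The Jacobian of $f$ is a nonconstant element of $\cM$.
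\end{Lemma}
\begin{proof}
Put $t=w_1\wedge w_2$ and $H=[w_1,w_2]$. Then $\alpha(t)>0$, $\alpha(w_i)<0$ and $\alpha(w_1)\alpha(w_2)=\alpha(t)^2$. We have $e(v)=(\alpha(v),\alpha(t))$ on $[t,w_1]$, and symmetrically on $[t,w_2]$. So $e$ identifies the cone over $H$ with the half-plane $\{c\cdot e\ge0\}$.

At a point $v\in\cB\setminus H$, the vector $e(v)$ has rational direction, because $v$ retracts to a divisorial point of $H$. Hence $f_\bullet$ sends irrational points of $H$ into $H$. By continuity it preserves $H$, and $f_*$ acts on the half-plane by $\Lambda$.

Consider a term $\alpha(v\wedge c')$ of~\eqref{e-poly}. If $c'$ retracts to $u\in(t,w_1]$, this term equals $\max\{e_1,\alpha(u)e_2/\alpha(t)\}$ on the half-plane. The case of $(t,w_2]$ is symmetric. If $c'$ retracts to $t$, the term is a positive multiple of $\max\{e_1,e_2\}$. Therefore $v\mapsto v(\Jac f)$ is concave and piecewise linear. The function $A$ is piecewise linear as well, with finitely many breaks, all in rational directions.

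Choose an affine coordinate $\tau$ on the line $\{c\cdot e=1\}$ whose origin is the eigenvector for $\lambda$. Put $\kappa=\mu/\lambda\in(0,1)$. By~\eqref{e-jac}, the function $\lambda A(\kappa\tau)-A(\tau)$ is concave. If $j(\tau)$ denotes the jump of $A'$ at $\tau$, this means that
\[
 \mu\,j(\kappa\tau)\le j(\tau).
\]
The function $j$ has finite support, and $j(0)=0$ because the eigendirection is irrational. For $\tau\ne0$ we have $j(\kappa^{n}\tau)=0$ when $|n|$ is large. Using the inequality for $n\ll0$ and for $n\gg0$, we get $j(\tau)\le0$ and $j(\tau)\ge0$.

So $A$ is linear, and then $v\mapsto v(\Jac f)$ is linear too. As $c_1e(w_1)+c_2e(w_2)=0$, this gives $\Jac f\in\cM$. If $\Jac f$ were constant, the linear form $A$ would be invariant under $\Lambda$, and hence zero. But $A$ is strictly monotone on $[t,w_1]$.
\end{proof}

Let $\Gamma\subset K^*$ be the group generated by $\cM$. We claim that $w_1$ is injective on $\Gamma/\C^*$. Suppose that $P,P'\in\cM$ satisfy $w_1(P)=w_1(P')$. Then $w_2(P)=w_2(P')$. Since $w_1$ has residue field $\C$, there is $\beta\in\C^*$ with $w_1(P-\beta P')>w_1(P)$, while $w_2(P-\beta P')\ge w_2(P)$. By~\eqref{e-neg}, $P=\beta P'$.

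Thus $\Gamma/\C^*$ is a subgroup of $\Z^2$ on which $f^*$ acts as multiplication by $\mu$. It is nonzero by Lemma~\ref{L-jac}, so it has rank two. A basis $u_1,u_2$ has rationally independent values, and is therefore algebraically independent. The field $K_0=\C(u_1,u_2)$ is the function field of a torus $T$, on which $f$ and $g$ induce monomial maps. The map $M$ induced by $f$ has no periodic curve, since no power of its matrix has a rational eigenvector.

The composita $K_0\cdot f^{n*}K$ form a decreasing sequence of finite extensions of $K_0$. They stabilize at a field $K'$, which is stable under $f^*$ and $g^*$ and satisfies $K'=K_0\cdot f^*K'$. Let $T'\to T$ be the normalization of $T$ in $K'$. Comparing degrees, we see that $T'$ is isomorphic over $T$ to its own pullback by the \'etale map $M$.

The branch curve of $T'\to T$ is thus totally invariant under $M$, so it is empty. By purity of the branch locus, $T'$ is an \'etale cover of $T$, that is, a torus. The maps induced on $T'$ lift monomial maps and are therefore monomial. For large $n$, the embedding $f^{n*}:K\to K'$ commutes with $f^*$ and $g^*$. It defines the map $\pi$ in (ii), and Theorem~\ref{T-atomic} is proved. \qed

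\subsection{Proof of Theorem~\ref{T-nonres}}
If $a(g)=\lambda_1(g)$, we conclude by Theorems~\ref{T-finite} and~\ref{T-atomic}. So assume that $a(g)\ne\lambda_1(g)$.

The function $\theta$ is bounded, so~\eqref{e-mult} shows that $a(g)^n$ and $b(g)^n$ are $O(\deg g^n)$. Hence $a(g),b(g)\le\lambda_1(g)$, and our assumption forces $\lambda_2(g)<\lambda_1(g)^2$. Write $\lambda_k=\lambda_1(k)$ and $\mu_k=\lambda_2(k)/\lambda_k$ for $k=f,g$. The eigenclass $\theta_g$ of $g$ is not proportional to $\theta$, so $\theta\cdot\theta_g>0$.

By~\eqref{e-mult} for $g$, the class $\theta_g$ is an eigenvector of $f^*$. The identity $f^*\theta\cdot f^*\theta_g=\lambda_2(f)\,\theta\cdot\theta_g$ shows that the eigenvalue is $\mu_f$. Hence $f_*\theta_g=\lambda_f\theta_g$, and $\theta_g$ is proportional to $Z_{v_*}$. The tree measure of $g$ is thus a point mass at $v_*$. If $v_*$ is quasimonomial, we apply Theorem~\ref{T-atomic} to $g$.

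Suppose that $v_*$ is infinitely singular. Theorem~\ref{T-finite}, applied to $g$, gives $(p,q)\ne(0,0)$ with $\mu_f^p\lambda_g^q=1$. Moving negative exponents to the other side, we get two words $k,k'$ in $f$ and $g$ with the same eigenvalue on $\theta_g$.

By Lemma~\ref{L-slope}, near $v_*$ these two maps are increasing and divide the multiplicity $m(U_v(v_*))$ by the same constant. So they agree at the infinitely many points near $v_*$ where the multiplicity jumps. By~\eqref{e-affine}, $d(k,v_*)=d(k',v_*)$. As $d(f,v_*)=\lambda_f$ and $d(g,v_*)=\mu_g$, this reads $\lambda_f^p\mu_g^q=1$.

Dividing the two relations gives $(\lambda_f/\mu_f)^p=(\lambda_g/\mu_g)^q$, so $pq>0$. Multiplying them gives $\lambda_2(f)^p\lambda_2(g)^q=1$, so $\lambda_2(f)=1$. Then $\mu_f=\lambda_f^{-1}$ and $\lambda_f^p=\lambda_g^q$, contrary to the hypothesis. \qed

\section{Maps of maximal topological degree}\label{S-max}
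We now prove Theorem~\ref{T-res}. We freely replace the maps by iterates, and write $d=\lambda_1(f)$ and $d'=\lambda_1(g)$.

\subsection{Regular weights}
Let $s=q/p>0$ be a rational number in lowest terms. Give $x$ and $y$ the degrees $1$ and $s$. Let $v_s$ be the opposite of this weighted degree, and let $f^{[s]}$ be the pair of leading forms of $f$. We call $f$ \emph{$s$-regular} if $f^{[s]}$ has degrees $(d,ds)$ and vanishes only at the origin.

In that case $f$ extends to a finite endomorphism of $X_s=\PP(1,p,q)$. It induces a rational map $h$ of degree $d$ on the line at infinity $E_s$. The points of $E_s$ correspond to the irreducible homogeneous curves in $\C^2$. Such a curve is \emph{exceptional} if its backward orbit under $h$ is finite. There are at most two exceptional curves.

If a map $k$ with $\lambda_2(k)=\lambda_1(k)^2$ satisfies $k_*v_s=cv_s$, then $c=\lambda_1(k)$. The weighted B\'ezout theorem then shows that $k$ is $s$-regular.

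We use the following result of Favre and Jonsson~\cite[Theorem~C and Section~5]{FJ4}: \emph{if $\lambda_2(f)=\lambda_1(f)^2>1$, then in suitable coordinates $f$ is either a skew product or extends holomorphically to a toric compactification of $\C^2$.}

Under our hypotheses the second case occurs. For a suitable iterate, each boundary curve $E$ satisfies $f^*E=c_EE$ with $c_E\le d$. Since $E$ has nonzero intersection with some boundary curve and $\lambda_2(f)=d^2$, we get $c_E=d$. Either some $v_s$ defines a boundary curve, or all the $v_s$ are monomial at the intersection of two such curves. In both cases $f_*v_s=dv_s$ for some $s$, so $f$ is $s$-regular.

\begin{Lemma}\label{L-interval}
After a change of coordinates, one of the following holds.
\begin{itemize}
\item[(A)] The map $f$ is $s$-regular for some $s$, with no exceptional curve.
\item[(B)] There are rational numbers $0<s_1<s_2$ such that $f^{[s]}=(x^d,y^d)$ for $s_1<s<s_2$, and $f$ is regular for $s_1$ and $s_2$. The only exceptional curve is $\{x=0\}$ for $s_1$, and $\{y=0\}$ for $s_2$.
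\end{itemize}
\end{Lemma}
\begin{proof}
Start with a regular weight $s$. We may assume that there are exceptional curves $\{u_i=0\}$ and that they are fixed. Then $u_i^{d-1}$ divides $\Jac f^{[s]}$, so
\[
 \sum_i\deg_su_i\le1+s .
\]
An irreducible homogeneous polynomial is a multiple of $x$, $y$ or $y^p-cx^q$. In the last case the inequality forces $p=1$ or $q=1$. So we may assume that $\{x=0\}$ is exceptional, the case of $\{y=0\}$ being symmetric. Then, up to scaling, $f^{[s']}=(x^d,y^d)$ for all $s'$ slightly larger than $s$.

Increase $s'$ as long as this remains true. If it remains true for all $s'$, then $f_1\in\C[x]$, which is excluded. Otherwise we reach a rational regular weight $s_2$ for which $\{y=0\}$ is exceptional.

By the inequality above, a second exceptional curve must have the form $\{x=cy^l\}$ with $s_2=1/l$. If there is one, replace $x$ by $x-cy^l$. This does not affect the leading forms for $s'<s_2$, and it allows us to increase $s'$ further. The positive integer $l$ decreases at each such step, so the process stops. Decreasing $s'$ in the same way produces $s_1$.
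\end{proof}

\begin{Lemma}\label{L-g}
An iterate of $g$ is regular for $s$ in case (A), and for both $s_1$ and $s_2$ in case (B).
\end{Lemma}
\begin{proof}
Let $t$ be a regular weight for $f$, and put $v=g_*v_t$. This is a divisorial valuation at infinity, and $f_*v=dv$. The local degree of a map at a divisorial valuation is the product of the ramification index and the residue degree. It is multiplicative under composition. Since $fg=gf$, the local degree of $f$ at $v$ equals its local degree at $v_t$, which is $d^2=\lambda_2(f)$. So $v$ has only one preimage under $f$.

Let $s$ be any regular weight. If the center of $v$ on $X_s$ is a point, then each preimage of this point is the center of a preimage of $v$, by going down. Hence the center is either $E_s$ or an exceptional point of $E_s$. In case (A) this shows that $v$ is proportional to $v_s$, and we are done.

In case (B), suppose that $v$ is proportional to neither $v_{s_1}$ nor $v_{s_2}$. The positions of its centers give
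\[
 -s_1v(x)<-v(y)<-s_2v(x).
\]
So $r=v(y)/v(x)$ is a rational number in $(s_1,s_2)$. The center of $v$ on $X_r$ is not exceptional, so $v$ is proportional to $v_r$. Then $g$ induces a nonconstant map $E_t\to E_r$ commuting with $f$. The preimages of the two exceptional points of $E_r$ are exceptional, so $t\ne s_1,s_2$.

Thus $g_\bullet$ maps the pair of valuations defined by $s_1$ and $s_2$ into itself. An iterate fixes one of them, and is then regular for that weight. So this valuation is totally invariant, and the other one is fixed as well.
\end{proof}

\subsection{The formal conjugacy}
Fix a weight $s$ for which both maps are regular. Consider pairs of formal series $\Theta=\sum_{j\ge0}\Theta_j$, where $j\in p^{-1}\N$ and the components of $\Theta_j$ are homogeneous of degrees $j$ less than those of $\Theta_0$. Let $N$ be a homogeneous substitution that multiplies degrees by $d$. The equation $\Theta\circ N=f\circ\Theta$ amounts to $\Theta_0\circ N=f^{[s]}\circ\Theta_0$ together with
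\begin{equation}\label{e-rec}
 \Theta_{j/d}\circ N=Df^{[s]}(\Theta_0)\,\Theta_j+B_j\qquad(j>0).
\end{equation}
Here $B_j$ is a polynomial in the $\Theta_i$ with $i<j$, and $\Theta_{j/d}=0$ if $j/d\notin p^{-1}\N$. When $Df^{[s]}(\Theta_0)$ is invertible, $\Theta_0$ determines $\Theta$.

In particular, there is a unique series $\Psi=(x,y)+\sum_{j>0}\Psi_j$ with rational terms such that $\Psi\circ f^{[s]}=f\circ\Psi$. The series $g\circ\Psi$ and $\Psi\circ g^{[s]}$ solve the same equation and have the same leading term. Hence $\Psi\circ g^{[s]}=g\circ\Psi$.

\begin{Prop}\label{P-poles}
The terms $\Psi_j$ have poles only along exceptional curves.
\end{Prop}
\begin{proof}
For $\gamma\in E_s$, let $n(\gamma)$ be the least $j$ such that $\Psi_j$ has a pole along $\gamma$. Let $\Pi$ be the set where $n(\gamma)<\infty$.

If $n(\gamma)=\infty$, then~\eqref{e-rec} shows that every $\Psi_i\circ f^{[s]}$ is regular along $\gamma$. So $n(h(\gamma))=\infty$, and therefore $h^{-1}(\Pi)\subset\Pi$.

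If $\gamma$ is not a critical curve of $f^{[s]}$, then comparing the first poles on the two sides of~\eqref{e-rec} gives
\[
 n(\gamma)=d\,n(h(\gamma)).
\]
The same relation holds for $g$, with $d'$ in place of $d$. If $\Pi$ were infinite, the set $\{1/n(\gamma):\gamma\in\Pi\}$ would be infinite, since each $\Psi_j$ has finitely many polar curves. Lemma~\ref{L-count} would then make $d$ and $d'$ dependent. So $\Pi$ is finite and backward invariant.
\end{proof}

In case (A), the $\Psi_j$ are polynomials and vanish for large $j$. Then $\Psi$ is a polynomial automorphism conjugating $f$ to $f^{[s]}$, which preserves the fibration $y^p/x^q$. This is excluded, so we are in case (B).

\subsection{Root systems}
Let $C$ be the cone of pairs $(i,j)\in\Z^2$ with $i+s_1j\le0$ and $i+s_2j\le0$. We have
\[
 f=\bigl(x^d(1+\varphi_1),\,y^d(1+\varphi_2)\bigr),
\]
where the $\varphi_i$ are supported in $C\setminus\{0\}$. Put $M(\xi,\eta)=(\xi^d,\eta^d)$. There is a unique solution
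\[
 \pi=\bigl(\xi(1+\psi_1),\,\eta(1+\psi_2)\bigr)
\]
of $\pi\circ M=f\circ\pi$ with formal series $\psi_i$ supported in $C\setminus\{0\}$. Indeed, the equations
\[
 (1+\psi_i)^d=\frac{1+\psi_i\circ M}{1+\varphi_i\circ\pi}
\]
determine the $\psi_i$ term by term. We shall show that these series are finite.

Take $s=s_1$, so that $f^{[s]}=(x^d,F(x,y))$. The map $h$ commutes with a rational map of independent degree and has exactly one exceptional point. By the one-variable classification~\cite{Ri,Er}, it is conjugate to a Chebyshev polynomial up to sign.

The polynomial $F(1,y)$ is semiconjugate to $h$ by $y\mapsto y^p$. So its Julia set is a finite union of analytic arcs, and it has no bounded Fatou component. By a theorem of Fatou~\cite{Fa1,EvS}, it too is affinely conjugate to a Chebyshev polynomial up to sign. Its inverse B\"ottcher coordinate is therefore $\eta+\beta_0+\beta_1/\eta$, with $\beta_1\ne0$.

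The leading part $\chi$ of $\pi$ for the weight $s$ satisfies $\chi\circ M=f^{[s]}\circ\chi$. Its first component is $\xi$, and at $\xi=1$ its second component is that inverse B\"ottcher coordinate. By homogeneity,
\[
 \chi(\xi,\eta)=\bigl(\xi,\ \eta+\beta_0\xi^{s}+\beta_1\xi^{2s}/\eta\bigr).
\]
All exponents that occur are integers, so $a=2s_1$ is a positive integer.

The series $\pi$ and $\Psi\circ\chi$ solve the same equation and have the same leading part, so they are equal by~\eqref{e-rec}. By Proposition~\ref{P-poles}, the terms of $\Psi$ lie in $\C[x^{\pm1},y]$. Each homogeneous term of $\pi$ is thus a Laurent polynomial invariant under the involution $(\xi,\eta)\mapsto(\xi,\beta_1\xi^a/\eta)$. It follows that the support of each component of $\pi$ is invariant under
\[
 r_1(i,j)=(i+aj,\,-j).
\]
The same argument at $s_2$ shows that $b=2/s_2$ is a positive integer, and that the supports are invariant under
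\[
 r_2(i,j)=(-i,\,j+bi).
\]

Now $ab=4s_1/s_2<4$. The matrix of $r_1r_2$ has determinant $1$ and trace $ab-2\in\{-1,0,1\}$, so it is a rotation of order $3$, $4$ or $6$. Accordingly, $r_1$ and $r_2$ generate a Weyl group of type $A_2$, $B_2$ or $G_2$.

A set that is invariant under such a rotation and contained in a half-plane is bounded. Hence the components of $\pi$ are Laurent polynomials. They are algebraically independent, since their leading terms for a weight in $(s_1,s_2)$ are $\xi$ and $\eta$. As $\pi\circ M=f\circ\pi$, this proves Theorem~\ref{T-res}, and with it Theorem~\ref{T-main}. \qed

\end{document}
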